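\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,microtype}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ex}{\operatorname{ex}}
\newcommand{\Forb}{\operatorname{Forb}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}

\title{The number of $H$-free graphs is not always $2^{O(\ex(n,H))}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
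Erd\H{o}s asked whether, for every graph $H$ containing a cycle, there are
only $2^{O(\ex(n,H))}$ $H$-free graphs on $n$ vertices. We show that the
answer is no. There is a connected bipartite graph $H$ containing a cycle
such that, for infinitely many $n$, the number of $H$-free graphs on $n$
vertices is at least $2^{c(\log n)^{1/4}\ex(n,H)}$. The same graph
disproves the balanced supersaturation conjecture of Morris and Saxton.
The graph $H$ forces every dense $H$-free graph to carry coordinates in a
finite field, and the densest examples need fields whose orders lie far
apart.
\end{abstract}

\section{Introduction}\label{sec:intro}

A guiding principle of extremal combinatorics is that the number of objects
avoiding a configuration is governed by the size of the largest one. For a
graph $H$, let $\ex(n,H)$ be the largest number of edges in an $H$-free
graph on $[n]$, and let $\Forb(n,H)$ be the number of $H$-free graphs on
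$[n]$. Taking subgraphs of an extremal graph, and listing edges, gives
\begin{equation}\label{eq:trivial}
 \ex(n,H)\le\log\Forb(n,H)\le2\ex(n,H)\log n.
\end{equation}
For forests the logarithmic factor may be needed. Erd\H{o}s asked whether
it can be removed whenever $H$ contains a cycle; see~\cite{kw,ms} and
\cite[Question~1]{fms}.

For non-bipartite $H$, Erd\H{o}s, Frankl and R\"odl~\cite{efr} showed that
the lower bound in~\eqref{eq:trivial} is asymptotically correct. Kleitman
and Winston~\cite{kw} answered the question for $C_4$. Balogh and
Samotij~\cite{bs} proved $\log\Forb(n,K_{s,t})=O(n^{2-1/s})$, and Morris
and Saxton~\cite{ms} proved $\log\Forb(n,C_{2\ell})=O(n^{1+1/\ell})$ using
hypergraph containers~\cite{bms,st}. Very recently, Yang~\cite{yang,yang2}
found the sharp constant in several cases: the ratio
$\log\Forb(n,H)/\ex(n,H)$ tends to $1$ for $K_{2,t}$ and $K_{3,3}$. For
$C_6$ it does not tend to $1$~\cite{ms}, but it is bounded. The most
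general result is due to Ferber, McKinley and Samotij~\cite{fms}, who
showed that the ratio is bounded whenever $\ex(n,H)=\Theta(n^\alpha)$ for
some $\alpha>1$. For sets without $k$-term progressions, the analogous
ratio was recently shown to be bounded by Morris, Ortega and
Ru\'e~\cite{mor}.

We answer Erd\H{o}s's question in the negative.

\begin{theorem}\label{thm:main}
There are a connected bipartite graph $H$ containing a cycle and a constant
$c>0$ such that, for infinitely many $n$,
\[
 \log\Forb(n,H)\ge c(\log n)^{1/4}\ex(n,H).
\]
\end{theorem}

Section~\ref{sec:graph} defines $H$ and reduces the theorem to an upper
bound on $\ex(n,H)$, Proposition~\ref{prop:main}. That bound is proved in
Sections~\ref{sec:clusters}--\ref{sec:coordinates}.
Section~\ref{sec:further} lists some open questions. Logarithms are to
base~$2$.

\subsection{Balanced supersaturation}

Morris and Saxton~\cite[Conjecture~1.6]{ms} proposed the following route
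to a positive answer. They conjectured that for every bipartite $H$ there
are $C,\eta,k_0>0$ such that every $n$-vertex graph $G$ with $k\ex(n,H)$
edges, $k\ge k_0$, has a nonempty family $\mathcal H$ of copies of $H$ in
which every nonempty set $\sigma$ of edges lies in at most
$C|\mathcal H|/(k^{(1+\eta)(|\sigma|-1)}e(G))$ members. They proved that
this implies $\log\Forb(n,H)=O(\ex(n,H))$~\cite[Proposition~1.7]{ms}.

\begin{corollary}
The conjecture of Morris and Saxton fails for a connected bipartite graph
containing a cycle.
\end{corollary}

\subsection{Outline of the proof}

A \emph{$t$-lift} of a graph replaces each vertex by $t$ vertices and each
edge by a perfect matching. A graph with $e$ edges has $(t!)^e$ lifts, each
with $te$ edges. Saxton and Thomason~\cite{stonline} and Morris and
Saxton~\cite{ms} used constructions of this kind, with $t$ fixed, to gain
a constant factor in the exponent, and Yang~\cite{yang2} showed that for
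Sidon sets this gain is optimal. We let $t\to\infty$. For this we need a
\emph{plateau}: multiplying the number of vertices by $t$ must raise the
extremal average degree by only a bounded factor. By~\cite{fms}, any
counterexample must have an extremal function that is not of the order of
a power of $n$.

We start from $K_{3,3}$-free graphs defined by two quadrics over
$\mathbb F_{3^m}$, which are relatives of the graphs of Brown~\cite{brown}
and of Alon, R\'onyai and Szab\'o~\cite{ars}. We thin them using two field
automorphisms. The thinning is cheapest when $m$ is a product of two
nearly equal coprime integers, and there are long gaps between such $m$.

The main task is to show that a single forbidden graph enforces all this
structure. The link of an edge in our graphs lies in a projective plane,
so we can compute there with cross-ratios, in the tradition of von Staudt.
One such computation expresses the disjunction of any finite list of
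contradictions, and $H$ is the graph that carries it out. Given a dense
$H$-free graph, we show that its cross-ratios behave consistently, extract
a finite field by a sum--product argument modelled on that of Bourgain,
Katz and Tao~\cite{bkt}, and recover the quadrics and the automorphisms.
Most steps may lose a small power of $n$, and we keep track of these
losses with Hrushovski's coarse dimension~\cite{hr,bb}. The last step
loses only a constant factor.

\section{The forbidden graph}\label{sec:graph}

Throughout, $h$ is a sufficiently large absolute integer and $\eps=1/h$.
In Section~\ref{sec:models} we define the graphs $\Gamma_k$ whose lifts we
count. In Sections~\ref{sec:networks} and~\ref{sec:one} we construct graphs
$H_N$ that lie in none of these lifts. We shall take $H=H_N$ for a large
constant $N$.

\subsection{The model graphs}\label{sec:models}

Call an integer $k>h$ \emph{admissible} if $k\equiv1\pmod h$, and put
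\[
 l=k+h,\qquad m=kl,\qquad q=3^m,\qquad K=\mathbb F_q,\qquad
 d_k=3^{2m-(m-k)/h}.
\]
As $k$ and $l$ are coprime, $K$ has an automorphism $\tau_2$ that is the
identity on $\mathbb F_{3^k}$ and cubes each element of $\mathbb F_{3^l}$.
Define $\tau_3$ by $\tau_2(z)=\tau_3(z)^3$. Then
$\Fix\tau_2=\mathbb F_{3^k}$ and $\Fix\tau_3=\mathbb F_{3^l}$. Let
$\gamma_1$ be the square of a generator of $K^*$, let
$\gamma_i=\tau_i(\gamma_1)$ for $i=2,3$, and let $\gamma_4=1$.

\begin{lemma}\label{lem:algebra}
\begin{enumerate}
\item[(a)] The $\gamma_i$ are distinct, and $\gamma_a\gamma_b^2=\gamma_c^3$
holds for exactly one ordered triple of distinct indices, namely $(2,4,3)$.
\item[(b)] For $i=2,3$ there is an additive subgroup $Z_i\le K$ of index at
most $q^2/d_k$ such that $\bigcap_{j=0}^{h-1}\gamma_i^{-j}Z_i$ is a
one-dimensional space over $\Fix\tau_i$ and
$\bigcap_{j=0}^{h}\gamma_i^{-j}Z_i=\{0\}$.
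\end{enumerate}
\end{lemma}

\begin{proof}
We have $\tau_3(z)=z^T$ with $3^l\le T\le3^{m-l}$. The $\gamma_i$ are the
powers of $\gamma_1$ with exponents $1,3T,T,0$, and $\gamma_1$ has order
greater than $9T$. So (a) is a statement about these four integers, which
is checked directly. For (b), let $e\in\{k,l\}$ be the degree of $K$ over
$\Fix\tau_i$, and let $\operatorname{Tr}$ be the trace to this subfield.
Let $Z_i$ consist of those $z$ with $\operatorname{Tr}(\gamma_i^{hj}z)=0$
for $0\le j<(e-1)/h$. The two intersections are the annihilators of
$\{1,\gamma_i,\dots,\gamma_i^{e-2}\}$ and of the basis
$\{1,\gamma_i,\dots,\gamma_i^{e-1}\}$.
\end{proof}

Fix a non-square $\nu\in K$, and let
\[
 Q(a)=a_1^2+a_2^2+a_3^2+\nu a_4^2,\qquad
 Q'(b)=\gamma_1b_1^2+\gamma_2b_2^2+\gamma_3b_3^2+\nu^{-1}b_4^2.
\]
Both discriminants are non-squares, so both forms define elliptic quadrics
in $\mathbb P^3(K)$. Such a quadric has $q^2+1$ points, no three of them
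collinear, and every plane through two of them meets it in a smooth conic.
Let $\Gamma_k$ be the bipartite graph with vertex classes
\begin{align*}
 &\{a\in K^4: Q(a)=0,\ a_4\ne0,\ \tau_2(a_1/a_4)-a_2/a_4\in\zeta_2+Z_2\},\\
 &\{b\in K^4: Q'(b)=0,\ b_4\ne0,\ \tau_3(b_1/b_4)-b_3/b_4\in\zeta_3+Z_3\},
\end{align*}
in which $a$ and $b$ are adjacent if $\langle a,b\rangle=\sum a_ib_i=1$.
By averaging, we choose $\zeta_2,\zeta_3$ so that each class represents at
least $d_k/3$ projective points. Keep exactly $d_k/3$ points on each side.
Each is orthogonal to at most $q+1$ points on the other side, and each
non-orthogonal pair gives $q-1$ edges. Hence
\begin{equation}\label{eq:dense}
 \text{$\Gamma_k$ has a subgraph with at most $qd_k$ vertices and at least
 $qd_k^2/10$ edges.}
\end{equation}

Two vertices with a common neighbour are not proportional. Three such
vertices are therefore linearly independent, so their common neighbours
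lie on an affine line missing the origin. Thus $\Gamma_k$ is
$K_{3,3}$-free.

\subsection{Networks}\label{sec:networks}

Fix an edge $x_0y_0$ of a bipartite graph, called the \emph{root edge}.
The other neighbours of $y_0$ are \emph{points}, the other neighbours of
$x_0$ are \emph{lines}, and the graph between the points and the lines is
the \emph{link}. In $\Gamma_k$ we have
$\langle x-x_0,y-y_0\rangle=\langle x,y\rangle-1$ for a point $x$ and a
line $y$. So the maps $x\mapsto[x-x_0]$ and $y\mapsto[y-y_0]$ embed the
link in the incidence graph of the projective plane
$\mathbb P(y_0^\perp)$.

A \emph{star} is a tuple $(x;y_1,y_2,y_3,y_4)$ consisting of a vertex of
the link and four distinct neighbours in the link. Its centre $x$ is a
point unless we say otherwise. A \emph{frame} is a star with one leaf
removed. A \emph{perspectivity} is a pair of disjoint stars, one centred
at a point and one at a line, in which corresponding leaves are adjacent.
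A \emph{wire} is a sequence $s_0,\dots,s_L$ of disjoint stars in which
consecutive stars form perspectivities, where $L=2^{12h+2}$.

In $\Gamma_k$ a star has a cross-ratio $c\in K\setminus\{0,1\}$, which is
preserved by perspectivities. In a coordinate with $y_1=\infty$,
\begin{equation}\label{eq:cross}
 f_2(c):=c=\frac{y_4-y_2}{y_3-y_2},\quad
 f_3(c):=1-c=\frac{y_4-y_3}{y_2-y_3},\quad
 f_4(c):=\frac c{c-1}=\frac{y_2-y_4}{y_3-y_4}.
\end{equation}

We use four kinds of \emph{gate}. Each is a point with several adjacent
lines, has some distinguished stars called \emph{terminals}, and imposes a
condition on their cross-ratios. The gate $D$ is a star with its fourth
leaf doubled. It has two terminals, and its condition is $c_0\ne c_1$. For
$i\in\{2,3,4\}$, the gate $B_i$ is a star in which the two leaves other
than $y_1$ and $y_i$ are doubled. It has four terminals, and
by~\eqref{eq:cross} they satisfy the condition
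\[
 f_i(c_{00})/f_i(c_{01})=f_i(c_{10})/f_i(c_{11}).
\]

The \emph{probe} $J_N$ reaches outside the link. It has a root edge, a
frame $\psi=(x;y_1,y_2,y_3)$, a further line $w$, and $N$ complete $N$-ary
trees of each height $0,1,2,3$. The \emph{level} of a tree vertex is the
height of the subtree below it. Each vertex $p$ of level $0$ is joined to
$w$ and to two private lines $\ell_p,\ell_p'$, both adjacent to $x$. The
terminals of the probe are the stars $(\psi,\ell_p)$ and $(\psi,\ell_p')$.

\begin{definition}
A \emph{network} $\cN$ consists of the probe $J_N$, finitely many gates,
and an assignment of a variable to each terminal. It is \emph{solvable}
if, for some admissible $k$, there are a locally injective homomorphism
$J_N\to\Gamma_k$ and values of the variables in $K\setminus\{0,1\}$ that
satisfy all gate conditions and agree with the cross-ratios at the
terminals of the probe.
\end{definition}

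To form the graph $H(\cN)$, take the probe, add disjoint copies of the
gates and one new star for each variable, and join each terminal to the
star of its variable by a new wire. All new vertices are joined to the
appropriate root, so that they lie in the link. A locally injective
homomorphism is injective on the link. Hence
\begin{equation}\label{eq:sound}
 \text{if $H(\cN)$ has a locally injective homomorphism to some
 $\Gamma_k$, then $\cN$ is solvable.}
\end{equation}

Now let $G$ be any bipartite graph with a root edge, and let $R$ be an
integer. A \emph{cluster} is a set of stars that contains $R$ disjoint
stars, and in which any two disjoint stars are joined by $R$ internally
disjoint wires. A gate \emph{holds} on a tuple of clusters if it has $R$
disjoint copies whose terminals lie in the respective clusters. A network
\emph{occurs} if its variables can be assigned clusters so that all its
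gates hold and some copy of the probe has its terminals in the assigned
clusters. In that case, if $R\ge v(H(\cN))$, then $G$ contains $H(\cN)$:
we embed the probe, the gates, the stars of the variables and the wires
greedily, in this order.

\subsection{One graph for many networks}\label{sec:one}

For $i=2,3$, let $E_i(a,b,c,d)$ abbreviate the four gates
\[
 B_i(a,y,u,u'),\quad B_i(b,y,v,v'),\quad B_i(c,z,u,u'),\quad
 B_i(d,z,v,v'),
\]
with six new variables. They imply $f_i(a)/f_i(b)=f_i(c)/f_i(d)$. We say
that $E_i$ holds on four clusters if these gates hold for some choice of
six further clusters.

\begin{definition}
A set $A$ of clusters is a \emph{palette} if
\begin{enumerate}
\item[(P1)] $E_i(a,b,a,b)$ and $E_i(a,a,b,b)$ hold for all $a,b\in A$ and
$i=2,3$;
\item[(P2)] for every $a\in A$ there is $b\in A$ such that $D(b,a)$ holds;
\item[(P3)] each kind of gate holds on some tuple from $A$.
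\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:one}
For every $N$ there is a connected bipartite graph $H_N$ containing a
cycle with the following properties, where $R=v(H_N)$.
\begin{enumerate}
\item[(a)] $H_N$ has no locally injective homomorphism to any $\Gamma_k$.
\item[(b)] In an $H_N$-free bipartite graph, every network with at most
$N$ gates that occurs with clusters from a palette is solvable.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cN_1,\dots,\cN_r$ be the unsolvable networks with at most $N$ gates.
A \emph{tie} of $\cN_i$ is a pair of its terminals with the same variable.
We build one network $\cN$. Start with a single probe and the gates of all
the $\cN_i$, giving each terminal its own variable. For each $i$ and each
tie of $\cN_i$, whose terminals now have variables $x,y$, add new variables
$c,e$ and
\[
 E_2(c,x,e,y),\qquad E_3(c,x,e,y).
\]
Writing $t=c/x=e/y$, these give $(1-t)(x-y)=0$. Next, for every way of
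choosing one tie from each $\cN_i$, with variables $x_i,c_i$, add new
variables $u_0,\dots,u_r$ and
\[
 E_2(c_i,x_i,u_{i-1},u_i)\quad(1\le i\le r),\qquad D(u_0,u_r).
\]
These imply that $c_i\ne x_i$ for some $i$. So in any solution of $\cN$
there is an $i$ such that $c\ne x$, and hence $x=y$, for every tie of
$\cN_i$. This would solve $\cN_i$. Thus $\cN$ is unsolvable, and
$H_N=H(\cN)$ satisfies (a) by~\eqref{eq:sound}.

For (b), suppose that $\cN_j$ occurs in a palette. We show that $\cN$
occurs. Keep the clusters on the terminals of $\cN_j$, and use (P3) for the
gates of the other $\cN_i$. For a tie of $\cN_j$ we have $x=y=a$, and we
set $c=e=b$ with $b$ as in (P2). For all other ties set $c=x$ and $e=y$.
Finally, set $u_i=c_j$ for $i<j$ and $u_i=x_j$ for $i\ge j$. All the added
gates hold by (P1) and (P2).
\end{proof}

\subsection{Reduction to an extremal bound}

Put $j_k=\lfloor\sqrt k/(10h)\rfloor$, $n_k=3^{j_k}qd_k$ and
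$\lambda=5\cdot3^{2h^2}$. The rest of the paper proves that $\ex(n,H_N)$
has the following plateaus.

\begin{proposition}\label{prop:main}
There is $N$ such that $\ex(n_k,H_N)\le2\lambda n_kd_k$ for all
sufficiently large admissible $k$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming
Proposition~\ref{prop:main}]
Let $H=H_N$ and $t=3^{j_k}$. The projection from a lift to its base graph
is locally injective. So by Proposition~\ref{prop:one}(a), every $t$-lift
of the graph in~\eqref{eq:dense} is $H$-free. Hence
\[
 \log\Forb(n_k,H)\ge\tfrac1{10}qd_k^2\log t!=\Omega(j_kn_kd_k).
\]
Since $\log n_k=\Theta(k^2)$, we have $j_k=\Theta((\log n_k)^{1/4})$.
\end{proof}

\section{Clusters in dense graphs}\label{sec:clusters}

Suppose that Proposition~\ref{prop:main} is false. Then for each $N$ there
are an admissible $k$ with $q\ge R^N$ and an $H_N$-free bipartite graph $G$
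with at most $n_k$ vertices and minimum degree at least $d=\lambda d_k$.
We take an ultraproduct over $N$, keep the same letters for the limit
objects, and derive a contradiction. In this section we construct clusters
in $G$ (Lemma~\ref{lem:cluster}) and show that typical pairs in a link have
few common neighbours (Proposition~\ref{prop:light}).

\subsection{Coarse dimension}

We work in the ultrapower of the hereditarily finite sets, with constants
for $N$, $k$ and $G$. This structure is $\aleph_1$-saturated. Internal sets
of vertices can serve as parameters, cardinalities are definable, and every
nonempty definable set has a definable element. Parameter sets are
countable, and from now on ``finite'' means standard finite.

The \emph{dimension} $\delta(X)$ of an internal set is the standard part of
$\log_q|X|$. Thus a set of size $R$ has dimension $0$, a set of size $d$
has dimension $2-\eps$, and $\delta(V(G))\le3$. For a tuple $a$, let
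$\delta(a/C)$ be the infimum of $\delta(X)$ over the $C$-definable sets
$X\ni a$. A \emph{conjugate} of $a$ over $C$ is a tuple of the same type
over $C$. Dimension depends only on types, and has the following
properties; see~\cite{hr} or~\cite[Section~2.1]{bb} for the first two.
\begin{enumerate}
\item[(D1)] $\delta(ab/C)=\delta(a/Cb)+\delta(b/C)$.
\item[(D2)] Every $C$-definable set $X$ has a \emph{generic} element $a$,
one with $\delta(a/C)=\delta(X)$. If $C\subseteq C'$, every $a$ has a
conjugate $a'$ over $C$ with $\delta(a'/C')=\delta(a/C)$.
\item[(D3)] There is an internal set of conjugates of $a$ over $C$ of
dimension $\delta(a/C)$. If every entry of $a$ has dimension at least $t$
over $C$, there is an internal family of pairwise disjoint conjugates of
dimension at least $t$.
\end{enumerate}
By saturation it suffices to check (D3) inside each $C$-definable set
containing $a$. For the second assertion, take a $C$-definable maximal
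disjoint subfamily and note that its union contains an entry of $a$.

By (D1), $I(a;b/C)=\delta(a/C)-\delta(a/Cb)$ obeys the usual rules for
conditional mutual information. We say that $a$ and $b$ are
\emph{independent} over $C$ if it vanishes. To \emph{duplicate} $a$ over $b$
means to choose, by (D2), a conjugate of $a$ over $b$ that is independent
over $b$ of everything chosen so far. Here and below we omit the current
parameter set when it is clear. By (D3), a gate holds as soon as it has one
suitable copy all of whose vertices have positive dimension over the
parameters defining the clusters.

Until Section~\ref{sec:automorphisms}, implied constants are absolute, and
$h$ is large in terms of them.

\subsection{Perspectivities}\label{sec:persp}

Let $\theta\in[0,1]$ be the largest number such that every internal
subgraph $(V',E')$ of every link of $G$ satisfies
$\delta(E')\le(2-\theta)\delta(V')$.

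\begin{lemma}\label{lem:balance}
If $uv$ is an edge of a link and $C$ contains the root edge, then
\begin{equation}\label{eq:bal}
 I(u;v/C)\ge\theta\min\{\delta(u/C),\delta(v/C)\}.
\end{equation}
If $uv$ is any edge of $G$ and $C$ is arbitrary, then
\begin{equation}\label{eq:balG}
 I(u;v/C)\ge\tfrac\theta{1+\theta}\min\{\delta(u/C),\delta(v/C)\}.
\end{equation}
Moreover, $\theta\le\frac12+O(\eps)$.
\end{lemma}

\begin{proof}
Write $a=\delta(u)\le b=\delta(v)$ and $e=\delta(uv)$. Take definable sets
containing $u$ and $v$ of nearly these dimensions, and shrink the larger to
the size of the smaller by keeping its vertices of highest degree. In a
link this gives $e-(b-a)\le(2-\theta)a$, which is~\eqref{eq:bal}.

For~\eqref{eq:balG}, duplicate $u$ over $v$, and then $v$ over the two
copies of $u$. We get a closed walk of length four and dimension at least
$4e-2a-2b$. Over $uv$, the opposite edge has dimension at least $3e-2a-2b$
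and its ends have dimensions at most $e-a$ and $e-b$. By~\eqref{eq:bal},
which is trivial if the walk is degenerate,
$3e-2a-2b\le(e-a)+(1-\theta)(e-b)$. This is~\eqref{eq:balG}.

A generic edge of $G$ has $e\ge b+2-\eps$, so
\begin{equation}\label{eq:generic}
 \tfrac\theta{1+\theta}\,a\le a+b-e\le a-2+\eps.
\end{equation}
Since $a\le3$, the last assertion follows.
\end{proof}

Fix a link and a parameter set containing its root edge. Until
Corollary~\ref{cor:theta} we allow $\delta$ to be multiplied by any positive
constant, which does not affect~\eqref{eq:bal}. Put $\mu=2-2\theta$, and let
$\eps\le\eta\le\eta_0$, where $\eta_0$ is a small absolute constant. The
symbols $\approx,\lesssim,\gtrsim$ allow an error $O(\eta)$. A path of
length $r\le3$ in the link is \emph{typical} if its vertices have dimension
$\approx2$, its edges have dimension $\approx2+\mu$, and the whole path has
dimension $\approx2+r\mu$. Subpaths of typical paths are typical, and a
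typical path extends to a longer one by duplication. For a typical path
$uvw$,
\begin{equation}\label{eq:codegree}
 \delta(v/uw)\approx2-4\theta+I(u;w).
\end{equation}

\begin{lemma}\label{lem:gap}
There is an absolute constant $0<c_0<\frac1{10}$ such that
$I(u;w)\le\frac12-c_0$ for every typical path $uvw$.
\end{lemma}

\begin{proof}
Applying~\eqref{eq:bal} to $uv$ over $w$ gives
$2-I(u;w)-\mu\gtrsim\theta\mu$, that is, $I(u;w)\lesssim2\theta^2$.
Suppose that $I(u;w)>\frac12-c_0$. In the rest of this proof we ignore
errors $O(c_0+\eta)$. Then $\theta=\frac12$, $\mu=1$ and
$I(u;w)=\delta(v/uw)=\frac12$.

Let $v'$ be a duplicate of $v$ over $uw$, and put $t=\delta(v'/uv)\le1$.
By~\eqref{eq:bal} for $wv'$ over $uv$, we have $t-\frac12\ge t/2$. So $t=1$
and $vuv'$ is typical. Also $\delta(w/uvv')=\frac12$ and
$\delta(vwv')\le4$, so $I(v;v')\ge\frac12$. Equality holds by the first
paragraph.

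Let $w'$ be a duplicate of $w$ over $uv$. The path $w'vuv'$ has dimension
$5$. Put $j=I(w';v')\le\frac12$. By~\eqref{eq:bal} for $vw'$ over $v'$, we
have $1-j\ge\frac34$. On the other hand, over $w'v'$ each of $u$ and $v$ has
dimension $\frac12+j$, and $uv$ has dimension $1+j$. So~\eqref{eq:bal} gives
$j\ge\frac12(\frac12+j)$, that is, $j\ge\frac12$. This is a contradiction.
\end{proof}

Given a typical path $xyzx'$, take four independent conjugates $y_iz_i$ of
$yz$ over $xx'$, and put $s=(x;y_1,\dots,y_4)$ and $s'=(x';z_1,\dots,z_4)$.
Exchanging the roots if necessary, we may assume that $x$ is a point.

\begin{lemma}\label{lem:persp}
The pair $(s,s')$ is a perspectivity, and each vertex of either star has
dimension at least $c_0$ over the other star. Moreover,
\begin{equation}\label{eq:free}
 \delta(x'/s)\gtrsim2-4I(y;x'),\qquad\delta(z_4/s)\gtrsim\mu-3I(y;x').
\end{equation}
\end{lemma}

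\begin{proof}
We have $I(y;x'/x)\approx I(y;x')-I(x;x')$. By independence over $xx'$, any
$r$ of the $y_i$ have mutual information at most $rI(y;x'/x)$ with $x'$ over
$x$. This gives~\eqref{eq:free}, where for the second bound we use
$I(y_4z_4;y_1y_2y_3/x)\le I(x';y_1y_2y_3/x)$. By Lemma~\ref{lem:gap},
$\delta(x'/s)\gtrsim4c_0$, and both $y$ and $z$ have dimension
$\gtrsim\frac12$ over $xx'$. In particular the leaves are distinct.

Let $U=xy_1y_2y_3$. Both $z_4$ and $x'$ have dimension $\gtrsim4c_0$ over
$U$, so by~\eqref{eq:bal},
\[
 \delta(z_4/s)\ge\delta(yz/xx')+I(z_4;x'/U)-\delta(y_4/U)
 \gtrsim(3\mu-2)+4c_0\theta-\mu\gtrsim2c_0.
\]
The other vertices are treated symmetrically.
\end{proof}

A \emph{chain} is a sequence of stars, centred alternately at points and
lines, in which consecutive stars form a conjugate of this perspectivity
and each star is independent of the earlier ones over its predecessor.
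The last condition says that the dimension of the sequence is
$\sum\delta(s_is_{i+1})-\sum\delta(s_i)$, where the second sum omits the two
ends. Hence chains can be reversed, and two chains that are independent
over a common end can be joined.

\begin{lemma}\label{lem:cluster}
There is a chain $s_{-1},s_0,\dots,s_{r+1}$, with $r\ge2$ even and $s_0$
centred at a point, such that the conjugates of $s_r$ over $s_0$ lie in a
cluster definable over $s_0$, and
\[
 I(s_r;s_0/s_{r+1})\le2\eps,\qquad I(s_0;s_r/s_{-1})\le2\eps.
\]
\end{lemma}

\begin{proof}
Let $M(r)$ be the infimum of $I(s_0;s_r)$ over all chains $s_0,\dots,s_r$
with $s_0$ centred at a point. This function is non-increasing and at most
$11$. So $M(r)-M(2r)\le\eps$ for some $r=2^i$ with $1\le i\le12h$. Take a
chain with $I(s_0;s_r)\le M(r)+\eps$ and extend it by one step at each end.
Then $I(s_r;s_0/s_{r+1})=I(s_r;s_0)-I(s_{r+1};s_0)\le2\eps$, and likewise
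at the other end.

Let $t,t'$ be independent conjugates of $s_r$ over $s_0$. They are the ends
of a chain $t=t_0,\dots,t_{2r}=t'$ with $t_r=s_0$. For $1\le i\le r$,
\[
 I(t_i;t'/t)=I(t_i;t')-I(t;t')\le I(s_0;t')-M(2r)\le2\eps.
\]
By Lemma~\ref{lem:persp} and symmetry, every interior vertex of this chain
has positive dimension over $tt'$.

Now let $t,t''$ be any two disjoint conjugates of $s_r$ over $s_0$. Insert
$L/(2r)-1\ge1$ duplicates of $s_r$ over $s_0$ between them. Join consecutive
stars as above, and replace each interior by a duplicate over its two ends.
The result is a wire from $t$ to $t''$ whose interior vertices have positive
dimension over $tt''$. By (D3) there are $R$ internally disjoint such wires,
and there are $R$ disjoint conjugates of $s_r$. By saturation, these
properties pass to a definable set containing all the conjugates.
\end{proof}

\subsection{Small codegrees}

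\begin{proposition}\label{prop:light}
Every typical path $xyz$ satisfies $\delta(y/xz)\approx0$.
\end{proposition}

\begin{proof}
Suppose that $\kappa=\delta(y/xz)$ exceeds a large multiple of $\eta$.
Extend the path to a typical path $xyzx'$ and apply
Lemma~\ref{lem:cluster}. Let $\cS$ be the cluster, and rename
$(s_r,s_{r+1})$ as $(s,s')$. Add $s_0$ to the parameters. This changes
dimensions of vertices of $s,s'$ by $O(\eps)$ whenever we condition on one
whole star. We show that $\{\cS\}$ is a palette in which the probe occurs.
The network with one variable and one gate $D$ then occurs, contrary to
Proposition~\ref{prop:one}(b).

Over $xs'$, any $i$ leaves of $s$ have dimension $\approx i\kappa$. Fix
$xs'$ and two of the leaves. Duplicate one remaining leaf over the other,
and then duplicate the other over the two copies of the first. The new
leaves have dimension $\gtrsim\kappa$ over the old ones, so all leaves are
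distinct. In this way we obtain a copy of each gate whose terminals are
conjugates of $s$ over $s_0$. Its vertices have positive dimension over
$s_0$. So every gate holds on $(\cS,\dots,\cS)$, and $\{\cS\}$ is a palette.

For the probe, let $\psi=(x;y_1,y_2,y_3)$. We find a line $w$ outside $\psi$
and adjacent to $z_4$ such that
\begin{equation}\label{eq:branch}
 \delta(y_4/\psi wz_4)>0,\qquad\delta(z_4/\psi wy_4)>0.
\end{equation}
If $\delta(z/yx')$ exceeds a large multiple of $\eta$, take $w=x'$.
Otherwise $I(y;x')\approx0$ by~\eqref{eq:codegree}, so
$\delta(z_4/s)\approx\mu$ by~\eqref{eq:free}. In this case let $w$ be a
duplicate of $y_4$ over $\psi z_4$. Then
$\delta(y_4/\psi wz_4)\gtrsim\kappa$. Also
$I(z_4;w/s)\lesssim\mu-\kappa$, so $\delta(z_4/sw)\gtrsim\kappa$.

By~\eqref{eq:branch}, there are internal sets $Y\ni y_4$ and $Z\ni z_4$ such
that the set of edges between them has larger dimension than $Y\cup Z$. We
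may assume that $(\psi,y)\in\cS$ for all $y\in Y$ and that
$Z\subseteq N(w)$. The graph between $Y$ and $Z$ has a subgraph of minimum
degree at least $R$. The trees of $J_N$ together with the lines
$\ell_p,\ell'_p$ form a forest, and we embed it greedily in this subgraph,
with level $0$ in $Z$.
\end{proof}

\begin{corollary}\label{cor:theta}
We have $\theta=\frac12+O(\eps)$.
\end{corollary}

\begin{proof}
By the definition of $\theta$, after rescaling $\delta$ some subgraph of a
link has $\delta(V')=2$ and $\delta(E')\ge4-2\theta-\eps$. By~\eqref{eq:bal},
its generic edge is typical with $\eta=\eps$. Extend this edge to a typical
path of length two, and compare~\eqref{eq:codegree} with
Proposition~\ref{prop:light}.
\end{proof}

From now on $\delta$ has its original scale and $\eta=\eps$, so
$\mu\approx1$. By Proposition~\ref{prop:light}, the ends of a typical path
of length two determine its middle vertex up to dimension $O(\eps)$.

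\section{A finite field}\label{sec:field}

In Section~\ref{sec:palette} we find a palette of dimension about $1$, and
in Section~\ref{sec:probes} we attach probes to it. By
Proposition~\ref{prop:one}, the gate conditions among its clusters are then
consistent. In Section~\ref{sec:sumproduct} we deduce that many of the
clusters have coordinates in an internal field.

Fix a generic edge of $G$, and call its conjugates \emph{regular}.
By~\eqref{eq:generic} and Corollary~\ref{cor:theta}, a regular edge has
dimension $\approx5$ and its ends have dimension $\approx3$.
By~\eqref{eq:bal},
\begin{equation}\label{eq:square}
 \parbox{0.85\textwidth}{a closed walk of four regular edges has dimension
 $\lesssim8$, and if it has dimension $\gtrsim8$, then each of its edges is
 typical in the link of the opposite edge.}
\end{equation}
Such walks exist, as in the proof of Lemma~\ref{lem:balance}. Fix one, take
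one of its edges $x_0y_0$ as the root edge, and extend the opposite edge by
duplication to a typical path $xyzx'$. Apply Lemmas~\ref{lem:persp}
and~\ref{lem:cluster} over $x_0y_0$. All edges that appear, including those
to the roots, are regular.

\subsection{A palette}\label{sec:palette}

In this subsection $x_0y_0$ is always among the parameters.
By~\eqref{eq:codegree}, the ends of a typical path of length two have mutual
information $\approx0$. So our perspectivity has dimension $\approx8$.
By~\eqref{eq:free}, over either star the other centre has dimension
$\approx2$ and each of the other leaves has dimension $\approx1$. Each star
has dimension $\approx6$.

\begin{lemma}\label{lem:frames}
Every frame of $s_r$ has dimension $\approx5$ over $s_0$, and every frame of
$s_0$ has dimension $\approx5$ over $s_r$.
\end{lemma}

\begin{proof}
By symmetry it suffices to consider the frame $\sigma=(x;y_1,y_2,y_3)$ of
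$s_r$. Let $\sigma'=(x';z_1,z_2,z_3)$ be the corresponding frame of
$s_{r+1}$. We work over $s_0$ and put $u=\delta(\sigma)\lesssim5$. Each of
the last two steps of the chain before $s_r$ adds dimension $\approx1$ to the
path of first leaves, so $\delta(y_1)\approx2$ by
Proposition~\ref{prop:light}. By Lemma~\ref{lem:cluster},
$\delta(\sigma'/\sigma)\gtrsim2$ and $\delta(x/\sigma')\gtrsim2$. Any two
leaves nearly determine $x$, so $\delta(y_i/\sigma'y_1)\gtrsim1$ for $i=2,3$.

Let $\tilde\sigma=(\tilde x;y_1,\tilde y_2,\tilde y_3)$ be a duplicate of
$\sigma$ over $\sigma'y_1$. Then
$\delta(\sigma\sigma'\tilde\sigma)\gtrsim u+3$. The paths
$y_2z_2\tilde y_2$, $y_3z_3\tilde y_3$, $z_2x'z_3$ and $y_1z_1x'$ are typical
over the root edge, so $\delta(\sigma'/\sigma\tilde\sigma)\approx0$.
Therefore
\[
 u+3\lesssim\delta(\sigma\tilde\sigma)\le2u-\delta(y_1)\approx2u-2.\qedhere
\]
\end{proof}

Write $s=s_r$ and $s_0=(\phi,a)$, where $a$ is the fourth leaf, and let
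$C_0=x_0y_0\phi$. Call the conjugates of $a$ over $C_0$ \emph{labels}. Each
label $b$ has a cluster $\cS_b$ definable over $C_0b$, and we let $b$ stand
for $\cS_b$ in gates. By Lemma~\ref{lem:frames}, for $C=C_0$ we have
\begin{equation}\label{eq:labelled}
 \delta(s/C)\approx6,\qquad
 \delta(a/C)\approx\delta(a/C\sigma)\approx1
 \quad\text{for every frame $\sigma$ of $s$.}
\end{equation}
The same holds over any $C\supseteq C_0$ for a conjugate of $(s,a)$ in which
$\delta(a/C)\approx1$ and $s$ is independent of $C$ over $C_0a$.

\begin{lemma}\label{lem:cube}
Assume~\eqref{eq:labelled}. There are conjugates $a_\omega$ of $a$ over $C$,
for $\omega=\omega_2\omega_3\omega_4\in\{0,1\}^3$, with the following
properties.
\begin{enumerate}
\item[(a)] Each $a_\omega$ has dimension $\approx1$ over $C$ and the four
labels on any face not containing $\omega$.
\item[(b)] The gate $B_i$ holds on each face on which $\omega_i$ is constant.
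\end{enumerate}
\end{lemma}

\begin{proof}
Work over $C$. Duplicate $y_4$, then $y_3$, then $y_2$, each over all the
other vertices present. We get a point with seven lines, of dimension
$\approx9$, containing eight conjugates $s_\omega$ of $s$. Choose $a_\omega$
so that $(s_\omega,a_\omega)$ is conjugate to $(s,a)$ and $a_\omega$ is
independent of everything else over $s_\omega$.

Let $y$ be a leaf of $s_\omega$ and $\sigma$ the remaining frame. Let $U$
consist of the centre, all leaves except $y$, and the labels of the stars
not containing $y$. Then $\delta(y/U)\approx1$, so
$I(a_\omega;U/\sigma)\le I(y;U/\sigma)\approx0$. Hence
$\delta(a_\omega/U)\approx1$, which gives (a).

Let $v$ be a vertex of the gate formed by a face. Take a corner of the face
whose star contains $v$, followed by the two adjacent corners. Each of these
three stars has a leaf, other than $v$, that lies in none of the earlier
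ones. So their labels have dimension $\gtrsim3$ over $v$. The four labels of
the face have dimension $\lesssim4$, so $v$ has dimension
$\gtrsim2+3-4=1$ over them. This gives (b).
\end{proof}

\begin{lemma}\label{lem:palette}
There are a frame $\psi$, an internal set $A$ of labels with
$\delta(A)\approx1$, and an internal family of distinct lines $\ell(a)$,
$a\in A$, with $(\psi,\ell(a))\in\cS_a$. The set $A$ is a palette, and
$D(a,b)$ holds for all distinct $a,b\in A$.
\end{lemma}

\begin{proof}
Work over $C_0$. For $i=2,3$, Lemma~\ref{lem:cube} gives a gate
$B_i(a,b,u,u')$ with $I(a;b)\approx0$ and $I(a;uu')\approx0$. Duplicate $b$
and $uu'$ separately over $a$. Write $s=(\psi,\ell)$, and let $C_1$ consist
of $C_0$, $\psi$ and these four duplicates. Both $a$ and $\ell$ have
dimension $\approx1$ over $C_1$. By (D3) there is a family of disjoint
conjugates $(a,\ell(a))$, $a\in A$, of $(a,\ell)$ over $C_1$, with
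$\delta(A)\approx1$.

Every $a\in A$ lies in a gate $B_i(a,b,\cdot,\cdot)$ with the same $b$. This
gives $E_i(a,a',a,a')$ for all $a,a'\in A$. Every $a\in A$ also lies in a
gate $B_i(a,\cdot,u,u')$ with the same $uu'$, which gives $E_i(a,a,a',a')$.
So (P1) holds. Each vertex of $(\psi,\ell(a))$ has dimension $\approx2$ over
$C_0a$, and hence $\gtrsim1$ over $C_0aa'$. So $D(a,a')$ holds if $a\ne a'$.
Finally, (P3) follows from Lemma~\ref{lem:cube}, applied over $C_1A$ to a
generic element of $A$.
\end{proof}

\subsection{Probes}\label{sec:probes}

Let $C$ contain $C_0$, $\psi$, $A$ and the map $a\mapsto\ell(a)$. Let
$A'\subseteq A$ be $C$-definable with $\delta(A')\approx1$, and let $x$ be
the centre of $\psi$.

\begin{lemma}\label{lem:level0}
There are a line $w$ and a $Cw$-definable set $V_0\subseteq N(w)$ with
$\delta(V_0)\approx2$, together with a definable choice of distinct
neighbours $\ell_p,\ell'_p\in\ell(A')$ of each $p\in V_0$, such that each line
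is chosen for at most $q^{1+O(\eps)}$ vertices $p$.
\end{lemma}

\begin{proof}
In this proof all parameters are displayed. Let $\ell,\ell'$ be independent
generic elements of $\ell(A')$ over $C$. The path $x_0y_0x$ has dimension
$\approx7$. Duplicating $y_0$ over $x_0x$ and using~\eqref{eq:square}, we see
that $\delta(x_0x)\approx6$. So the cycle $x_0\ell x\ell'$ has dimension
$\approx8$. Let $p$ be a duplicate of $x$ over $x_0\ell\ell'$. Then
$\delta(\ell\ell'p/C)\approx3$. The path $x\ell'p$ is typical in the link of
$x_0\ell$, so $\delta(\ell'/x_0\ell xp)\approx0$ and
$\delta(xp/x_0\ell)\approx4$.

Let $\ell''$ be a duplicate of $\ell$ over $x_0xp$, and put
$t=\delta(\ell''/x_0\ell)\lesssim2$. By~\eqref{eq:bal}, each edge of the path
$x\ell''p$ has dimension $\lesssim2+t/2$ over $x_0\ell$. So the whole path has
dimension $\lesssim4$ over $x_0\ell$, which forces
$\delta(\ell/x_0xp)\approx0$. It follows that $\delta(p/C)\approx3$.

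Let $w$ be a duplicate of $\ell$ over $x_0p$. Then $\delta(w/Cp)\gtrsim7-6=1$
and $\delta(w/C)\lesssim2$, so $\delta(p/Cw)\gtrsim2$. The cycle
$x_0\ell pw$ has dimension $\gtrsim8$, so $\delta(p/Cw\ell)\lesssim1$
by~\eqref{eq:square}, and likewise for $\ell'$. Hence $(p,\ell,\ell')$ lies
in a $Cw$-definable set of triples, with the same adjacencies, in which each
line appears with at most $q^{1+O(\eps)}$ vertices $p$. Let $V_0$ be the
projection of this set to the first coordinate.
\end{proof}

Add $w$ to $C$, and discard the few $p$ for which $\{p,\ell_p,\ell_p'\}$ meets
$x_0y_0\psi w$. Call $\{p,\ell_p,\ell'_p\}$ the \emph{support} of $p$ at level
$0$. At higher levels the support of a vertex is the vertex itself. For
$i=0,1,2$, let $V_{i+1}$ be the set of vertices outside $x_0y_0\psi w$ and
$\ell(A')$ that have $R$ neighbours in $V_i$ with disjoint supports.

Choose definably $d$ neighbours $N^+(v)$ of each vertex $v$. A \emph{generic
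walk} is a sequence $v_0v_1v_2$ in which $v_0$ is generic in $V_0$ and
$v_{i+1}$ is generic in $N^+(v_i)$ over $v_0\dots v_i$. By (D2), a definable
property of every generic choice of $v_{i+1}$ holds for at least $d/2$
neighbours of $v_i$.

\begin{lemma}\label{lem:levels}
Every generic walk satisfies $v_0,v_2\in V_2$ and $v_1\in V_1\cap V_3$.
Moreover, $\delta(v_1)\gtrsim\frac83$ and $\delta(v_1/v_2)\gtrsim\frac53$.
\end{lemma}

\begin{proof}
By~\eqref{eq:balG}, $\delta(v_1)\approx2+I(v_0;v_1)\gtrsim\frac83$. Since
vertices have dimension at most $3$, we get $\delta(v_0/v_1)\gtrsim1$ and
$\delta(v_1/v_2)\gtrsim\frac53$. Let $\ell$ be a line in the support of
$v_0$, so that $\delta(\ell)\approx\delta(v_0/\ell)\approx1$. If
$\delta(\ell/v_1)=0$, then $\delta(v_1/\ell)\lesssim2$ and
$I(v_0;v_1/\ell)\approx0$, contrary to~\eqref{eq:balG}. So $v_1\in V_1$ by
(D3). The other memberships follow in turn.
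\end{proof}

A \emph{forest} is a finite family of rooted trees in $G$ in which each
vertex has a level $i$ and lies in $V_i$, its children have level $i-1$, and
all supports are disjoint. Every forest extends greedily to a copy of $J_N$
whose terminals lie in clusters from $A'$.

\subsection{A sum--product argument}\label{sec:sumproduct}

Let $\cR$ be the commutative $\mathbb F_3$-algebra generated by the labels in
$A$, with all $a$, $1-a$ and $a-b$ $(a\ne b)$ inverted, modulo the conditions
of all gates $B_i$ that hold on $A$. By Section~\ref{sec:probes} and
Proposition~\ref{prop:one}(b), every finite part of this presentation has a
solution in a field. So $\cR\ne0$.

\begin{proposition}\label{prop:field}
There is an internal set $A'\subseteq A$ with $\delta(A')\approx1$ such that
\[
 F=\{(c_1-c_2)/(c_3-c_4):c_i\in A',\ c_3\ne c_4\}
\]
is a subfield of $\cR$. Its equality and operations are internal in the
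$c_i$, and $\delta(F)\lesssim1$.
\end{proposition}

The ring $\cR$ is not internal, so we cannot quote the usual results of
additive combinatorics~\cite{tv}, and we adapt their proofs instead. A
\emph{term} is a rational expression in labels with the permitted
denominators. A \emph{parametrized set} is the image $t(\Omega)\subseteq\cR$
of an internal set $\Omega$ under a term. Let $\|X\|$ be the infimum of
$\delta(\Omega)$ over all parametrized sets containing $X$.

An equation in $\cR$ has a finite derivation. There are countably many shapes
of derivation, and having one of a given shape is a $C$-definable condition
on the labels. So equations are preserved by conjugation over $C$. Moreover,
if $t$ is injective on a $C$-definable set $\Omega$, and $t(a)=t'(b)$ with
$a\in\Omega$, then $a$ is definable over $Cb$. We then say that $b$
\emph{determines} $a$.

\begin{lemma}\label{lem:ruzsa}
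Let $X,Y$ be nonempty sets parametrized over $C$.
\begin{enumerate}
\item[(a)] Every element of $X$ equals $t(b)$ for a term $t$ and a tuple $b$,
its \emph{name}, with $\delta(b/C)\le\|X\|+\eps$.
\item[(b)] Every injectively parametrized subset of $X$ has
$\delta(\Omega)\le\|X\|$. Equality holds for some restriction of the given
parametrization of $X$.
\item[(c)] $X\subseteq T+Y-Y$ for some parametrized $T$ with
$\|T\|\le\|X-Y\|-\|Y\|+\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
By saturation, a cover of $X$ uses finitely many shapes of derivation. So a
nearly optimal cover can be chosen definable over $C$. This gives (a), with
any positive error in place of $\eps$. The first part of (b) follows, because
a name determines the corresponding element of $\Omega$.

For each $j$, take a maximal set of parameters of $X$ such that no two of
their values are equal by one of the first $j$ shapes. These values cover
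$X$, so this set has dimension at least $\|X\|$. Saturation gives one set that
works for all $j$, proving (b). If (c) fails, the same argument with
congruence modulo $Y-Y$ gives a set $\Omega$ with pairwise incongruent values
and $\delta(\Omega)>\|X-Y\|-\|Y\|$. Together with an optimal injective family
in $Y$, it contradicts (b) for $X-Y$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:field}]
Apply Lemma~\ref{lem:cube} over $C$ to a generic element of $A$. Give the
leaves of the cube the following values in $\cR$:
\[
 y_2^0=0,\quad y_3^0=1,\quad y_4^0=a_{000},\quad
 y_2^1=v=1-\frac{1-a_{000}}{1-a_{100}},\quad
 y_3^1=u=\frac{a_{000}}{a_{010}},\quad y_4^1=z=a_{001}.
\]
Call a corner \emph{correct} if the differences of its three values are units
and its label satisfies~\eqref{eq:cross}. The corner $000$ and its three
neighbours are correct. If three corners of a face are correct, the condition
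of its gate shows that the fourth is correct. So $111$ is correct, and with
$c=a_{111}$,
\begin{equation}\label{eq:linear}
 z=cu+(1-c)v.
\end{equation}
Add $a_{000}$ to $C$, and identify $u$ and $v$ with the labels defining them.
Distinct values of $u$ differ by units, and the same holds for $v$. By
Lemma~\ref{lem:cube}(a), any three of $u,v,z,c$ have dimension $\approx3$.

Suppose that $X$ is an internal set of conjugates of one of these four
entries, with $\delta(X)\approx1$. We may add $X$ to $C$ and replace the
quadruple by a conjugate in which that entry is generic in $X$ and the rest is
independent of $X$ over it. This preserves the properties above. We call this
step \emph{restricting to $X$}.

\begin{claim}
We may assume that $z\in Z$ and $v\in V$, where $Z$ and $V$ are $C$-definable
sets with $\|Z-Z\|\lesssim1$ and $\|V-V\|\lesssim1$.
\end{claim}

\begin{proof}
This is the Balog--Szemer\'edi--Gowers argument. Let $Z$ be an internal set of
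conjugates of $z$ over $Ccu$ with $\delta(Z)\approx1$. Choose
$\Omega\subseteq Z^2$ of dimension $\|Z-Z\|$ on which subtraction is
injective. Over $C'=CcuZ\Omega$, take $(z_1,z_2)$ generic in $\Omega$, and
then $z_3$ generic in $Z$. Let $v_i$ satisfy $z_i=cu+(1-c)v_i$. For $i=1,2$ we
have $\delta(uz_iz_3/Cc)\gtrsim3$, so $\delta(u/Ccz_iz_3)\gtrsim1$. Duplicate
$uv_iv_3$ over $Ccz_iz_3$ for $i=1,2$, obtaining $u'v_1'v_3'$ and
$u''v_2''v_3''$. Then
\[
 z_1-z_2=(1-c)(v_1'-v_3'+v_3''-v_2'').
\]
Over $C'$, the four labels on the right determine $z_1,z_2$, and then
$u',z_3,u''$. So $\delta(\Omega)+3\lesssim4$. Restrict to $Z$, and repeat the
argument with the roles of $z$ and $v$ exchanged.
\end{proof}

Let $U$ be an internal set of conjugates of $u$ over $Cc$ with
$\delta(U)\approx1$. We show that $\|3U-3U\|\lesssim1$. Choose
$\Omega\subseteq U^6$ as in Lemma~\ref{lem:ruzsa}(b) for the alternating sum,
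and let $(u_1,\dots,u_6)$ be generic in it. Independently for each $i$,
complete $u_i$ to a conjugate $u_iv_iz_i$ of $uvz$ over $Cc$. Then
\begin{align*}
 c\sum_i(-1)^{i-1}u_i={}&z_1-(z_2-z_3)-(z_4-z_5)-z_6\\
 &-(1-c)\bigl((v_1-v_2)+(v_3-v_4)+(v_5-v_6)\bigr).
\end{align*}
The seven quantities on the right have names of dimension $\lesssim1$. These
names determine all the $u_i$, and then $v_1,v_2,z_2,z_3,\dots$ in turn. So
$\delta(\Omega)+6\lesssim7$, as required. Restrict to $U$.

Write $X\prec Y$ if $X\subseteq T+Y$ with $\|T\|\approx0$. By
Lemma~\ref{lem:ruzsa}(c), $2U-2U\prec U-U$. Let $A'$ be an internal set of
conjugates of $c$ with $\delta(A')\approx1$. By~\eqref{eq:linear} and (D3),
for each $c\in A'$ there is an internal $U_c\subseteq U$ of dimension
$\approx1$ such that $cU_c$ lies in a translate of $Z$.
Lemma~\ref{lem:ruzsa}(c) gives $U\prec U_c-U_c$ and $Z\prec c(U_c-U_c)$. Fix
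$c_*\in A'$. Then $cU\prec Z-Z\prec c_*(2U-2U)$, so every $\xi\in A'/c_*$
satisfies
\begin{equation}\label{eq:dilate}
 \xi U\prec U-U.
\end{equation}
At the cost of a larger constant, this property passes to sums, differences
and products. It is equivalent to $\|U-\xi U\|\lesssim1$, so it also passes to
inverses of units.

An injectively parametrized set $t(\Omega)$ of elements
satisfying~\eqref{eq:dilate} has $\delta(\Omega)\lesssim1$. To see this, take
$b$ generic in $\Omega$, put $\xi=t(b)$, and take $(u_1,u_2)$ generic in $U^2$
over $b$. The element $u_1-\xi u_2$ has a name of dimension $\lesssim1$ over
$b$. Let $(u_3,u_4)$ be a duplicate of $(u_1,u_2)$ over $b$ and this name.
Then $\delta(u_1u_2u_3u_4/b)\gtrsim3$, so the two pairs differ and
$\xi=(u_1-u_3)/(u_2-u_4)$. Hence the $u_i$ determine $b$, and
$\delta(\Omega)+3\lesssim4$.

Now let $\xi$ be a difference or a product of two elements of $F$. By the last
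paragraph, the map $(c_1,c_2)\mapsto(c_1+\xi c_2)/c_*$ is not injective on
$A'\times A'$. Any collision shows that $\xi\in F$. So $F$ is a ring, and its
nonzero elements are visibly invertible in $F$. Two elements of $F$ are
unequal exactly when their difference equals a ratio with $c_1\ne c_2$. Thus
equality and its negation are both countable unions of internal relations,
and so they are internal by saturation. The same applies to the graphs of the
operations. Finally, $\delta(F)\lesssim1$ by the last paragraph.
\end{proof}

\section{Coordinates}\label{sec:coordinates}

We now extend the coordinates from the lines $\ell(A')$ to half of the
neighbours of some vertex in each class of $G$. This bounds $|F|$ from above
(Lemma~\ref{lem:order}) and bounds $d$ in terms of two subfields of $F$
(Lemma~\ref{lem:auto}). The two bounds are incompatible.

Fix distinct $c_*,c_{**}\in A'$, and give the line $\ell(c)$ the coordinate
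$t(\ell(c))=(c-c_*)/(c_{**}-c_*)\in F$. Add $A'$, $F$ and $t$ to $C$, and apply
Section~\ref{sec:probes} to $A'$.

Consider a forest and a countable subfield of $F$. Countably many gates
witness the arithmetic of this subfield, and by
Proposition~\ref{prop:one}(b) every finite set of them is solvable together
with a probe containing the forest. By saturation we obtain a
\emph{realization}. This consists of a locally injective homomorphism
$v\mapsto\bar v$ from the probe to a model graph, and an embedding of the
subfield in the field $K$ of that graph, such that the cross-ratios at the
terminals of the forest are given by one affine function of $t(\ell)$. The
model graph may vary with the forest, and its index is unrelated to the
integer $k$ attached to $G$. The symbols $K,Q,Q',\gamma_i,\tau_i,Z_i$ now refer
to the realization. We always take the subfield to contain the elements under
discussion, and regard it as a subfield of $K$. We write the argument for
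$\bar x_0$ on the quadric $Q$; the other case is symmetric.

\subsection{Two stereographic projections}

For $p\in V_0$, let $\rho_0(p)\in F^3$ be the coefficient vector of the
polynomial $(T-t(\ell_p))(T-t(\ell'_p))$.

\begin{lemma}\label{lem:rho0}
In every realization there is a linear isomorphism $K^3\to\bar w^\perp$ taking
$\rho_0(p)$ to a multiple of $\bar p-\bar x_0$ for each $p$ of level $0$.
\end{lemma}

\begin{proof}
The common neighbours of $\bar x_0$ and $\bar x$ lie on the smooth conic
$Q'=0$ in $\mathbb P((\bar x-\bar x_0)^\perp)$. Their position in the pencil of
lines through $\bar x$ in the link is their projection from the point
$\bar y_0$ of this conic. Hence there is a quadratic parametrization $\beta(T)$
of the conic with $\bar\ell$ proportional to $\beta(t(\ell))$. The linear map
$v\mapsto\langle v,\beta(T)\rangle$ has kernel $K(\bar x-\bar x_0)$, and it
takes $\bar p-\bar x_0$ to a polynomial vanishing at $t(\ell_p)$ and
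$t(\ell_p')$. Its restriction to $\bar w^\perp$ is an isomorphism unless
$\bar x$ is adjacent to $\bar w$. But in that case the images of $x_0,x,p$ and
$w,\ell_p,\ell_p'$ would form a $K_{3,3}$.
\end{proof}

We use the next construction twice. For $i=0$, consider the affine space
$\langle\cdot,\bar w\rangle=1$, the form $Q_0=Q$ and the centre $o=\bar x_0$.
For $i=1$, consider the affine space $K^4$, the form $Q_1=Q'$ and the centre
$o=\bar w$. For an affine function $g$ with linear part $g'$, define a
quadratic form on the space of directions by
\[
 \Psi(g)(v)=g(o)Q_i(v)-2Q_i(o,v)g'(v),
\]
where $Q_i(\cdot,\cdot)$ is the associated bilinear form. The map $\Psi$ is
linear. It is injective, since on the space of directions $Q_i$ is irreducible
over $K$ and $Q_i(o,\cdot)\ne0$. For $z$ on the quadric,
\begin{equation}\label{eq:stereo}
 \Psi(g)(z-o)=Q_i(z-o)\,g(z).
\end{equation}
If $z$ is the image of a vertex of level $i$, then $Q_i(z-o)\ne0$, because $z$
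and $o$ are distinct and have a common neighbour.

Let $v$ have level $i+1$, and put $g_v=\langle\cdot,\bar v\rangle-1$. The
children of $v$ are mapped to the section $Q_i=g_v=0$, which is a smooth conic
or a smooth quadric surface. Its projection from $o$ is dense in an irreducible
hypersurface $\Sigma_v\subseteq\mathbb P^{i+2}$. If $g_v(o)\ne0$, this is the
quadric $\Psi(g_v)=0$. Otherwise it is the hyperplane $g_v'=0$, and we call
$v$ \emph{flat}. In both cases $\Sigma_v$ determines $g_v$ up to a scalar. This
determines $\bar v$: for $i=0$ it gives the direction of $\bar v-\bar w$, and
the line from $\bar w$ in this direction meets $Q'=0$ just once more.

\begin{lemma}\label{lem:rho}
There are $C$-definable sets $W_1\subseteq V_1$ and $W_2\subseteq V_2$, with
$v_1\in W_1$ and $v_2\in W_2$ for every generic walk, and internal maps
$\rho_1\colon W_1\to F^4$ and $\rho_2\colon W_2\to\Lambda$, where $\Lambda$ is a
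space of quadratic forms on $F^4$ spanned by the image of $\rho_2$. They have
the following properties.
\begin{enumerate}
\item[(a)] Every forest can be enlarged so that, in each realization, the
vectors $\rho_1(y)$ at level $1$ and $\rho_2(u)$ at level $2$ are carried by
injective linear maps to nonzero multiples of $\bar y-\bar w$ and
$(\bar u,1)$, respectively.
\item[(b)] If $y\in W_1$ and $u\in W_2$ are adjacent, then $\rho_2(u)$ vanishes
at $\rho_1(y)$.
\item[(c)] For $i=1,2$, the neighbours in $W_i$ of a vertex of $V_{i+1}$ have
pairwise non-proportional images under $\rho_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $W_0=V_0$. We construct $\rho_{i+1}$ from $\rho_i$ for $i=0,1$, identifying
$\rho_i$ with the direction from $o$ by Lemma~\ref{lem:rho0} or by (a). Call
$v\in V_{i+1}$ \emph{readable} if $i=0$, or if $v$ has at least $q^{3/2}$
neighbours in $W_1$. Call a finite set of its neighbours in $W_i$, with
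disjoint supports, \emph{determining} if the quadratic forms vanishing on their
$\rho_i$-values have a common zero set of projective dimension at least $i+1$.

A readable vertex has determining sets avoiding any given finite set. For
$i=0$ any five neighbours will do, since in a realization they give distinct
points on an irreducible curve of degree at most two. For $i=1$, a variety of
dimension at most one cut out by quadrics has $O(|F|)$ points over $F$. So by
(c) the zero set is large enough if we use all available neighbours, and
finitely many of them impose the same linear conditions.

If a determining set is among the children of $v$, then in a realization its
zero set lies in $\Sigma_v$, and so equals $\Sigma_v$. Comparing two
determining sets with a third that is disjoint from both, we see that this
zero set is a hypersurface $\Sigma(v)$ over $F$ depending only on $v$. In the
same way, $\Sigma(v)$ contains the $\rho_i$-value of every neighbour of $v$ in
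$W_i$. Two readable neighbours of a vertex of $V_{i+2}$ have distinct
hypersurfaces, by local injectivity.

Let $W_{i+1}$ consist of the readable vertices that are not flat, and let
$\rho_{i+1}(v)$ be an equation of $\Sigma(v)$. Enlarge each forest by giving its
readable vertices determining sets of children. Since $\Psi$ is linear and
injective, (a) follows; for $i=0$ note that
$g_y=\langle\cdot,\bar y-\bar w\rangle$ on the affine space. In particular, any
five values of $\rho_1$ are linearly dependent, so we may regard them as
vectors in $F^4$. We have also proved (b) and (c).

Finally, consider a generic walk. The flat neighbours of $v_0$ in $V_1$ give
distinct lines through $\rho_0(v_0)$. There are at most $|F|+1$ of these, so
$v_1\in W_1$. By Lemma~\ref{lem:levels}, $v_2$ is readable. The flat readable
neighbours $u$ of $v_1$ give distinct planes through $\rho_1(v_1)$. In a
realization these planes have dual coordinates $\bar u$ on an elliptic quadric,
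so no three of them are collinear in the dual space. There are therefore at
most $|F|+2$ of them, and $v_2\in W_2$.
\end{proof}

\subsection{The quadrics and the order of the field}

Fix a generic walk $v_0v_1v_2$. Then $v_0$ has at least $d/2$ neighbours in
$W_1$, and $v_1$ has at least $d/2$ neighbours in $W_2$. For $y\in W_1$, let
$\rho^*(y)\in\Lambda^*$ be evaluation at $\rho_1(y)$.

\begin{lemma}\label{lem:frame}
We have $\dim\Lambda=5$. There are elements $\gamma_1',\dots,\gamma_4'\in F$,
an internal map $\chi\colon W_1\cup W_2\to F^4$ and a finite set
$S\subseteq(W_1\cup W_2)\setminus\{v_0,v_1\}$ such that the following holds in
every realization of an enlarged forest containing $S$ at levels $1$ and $2$.
We have $\gamma_i'=\gamma_i$ for all $i$, and at each of these two levels one
invertible diagonal matrix takes every $\chi(v)$ to a multiple of $\bar v$.
\end{lemma}

\begin{proof}
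Take three distinct generic neighbours $y$ of $v_0$. Each has at least $d/2$
neighbours in $W_2$, which give distinct points of $\mathbb P(\Lambda)$. As in
the previous proof, choose finitely many of them such that the quadratic forms
vanishing on them have a zero set of dimension at least two. In a realization,
this zero set is the section of the cone
$\{(a,t):Q(a)=0\}\subseteq\mathbb P^4$ by the hyperplane
$\langle a,\bar y\rangle=t$. The three sections are distinct. So they span
$\mathbb P^4$, and by B\'ezout's theorem the cone is the only quadric
containing them. Thus $\dim\Lambda=5$, and one quadratic form on $\Lambda$
defines this cone in every realization containing the chosen vertices.

By~\eqref{eq:stereo}, $\rho^*(y)$ then corresponds to a nonzero multiple of
$(\bar y,-1)$. Repeating the argument with three generic neighbours of $v_1$,
we get a quadratic form on $\Lambda^*$ defining the cone over $Q'$. Let $S$
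consist of the chosen vertices; they can be taken different from $v_0,v_1$.

The two forms have kernels spanned by some $e\in\Lambda$ and
$e^*\in\Lambda^*$, and $\Lambda=\ker e^*\oplus Fe$. They induce nondegenerate
forms on $\ker e^*$ and on its dual. Composing these gives an $F$-linear
operator on $\ker e^*$, which in each realization is a scalar multiple of
$\operatorname{diag}(\gamma_1,\dots,\gamma_4)$. Its eigenvalues are distinct,
and the homogeneous relation in Lemma~\ref{lem:algebra}(a) determines their
order. So the Galois group over $F$ fixes each of them, and they lie in $F$.
Divide them by the fourth to get the $\gamma_i'$. For $u\in W_2$, let $\chi(u)$
list the coordinates of $\rho_2(u)$ modulo $e$ in an eigenbasis. For $y\in W_1$,
let $\chi(y)$ list the values of $\rho^*(y)$ on this basis.
\end{proof}

\begin{lemma}\label{lem:order}
We have $|F|\le4n_k/d\le3^{j_k}q$.
\end{lemma}

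\begin{proof}
Let $W$ be the set of vertices of $W_1\cap V_3$ with at least $d/2$ neighbours
in $W_2$. It contains $v_1$, so $\delta(W)\gtrsim\frac83$. The maps $\rho_2$ and
$\rho^*$ take the graph between $W_2$ and $W$ to the point--hyperplane incidence
graph of $\mathbb P^4(F)$. By Lemma~\ref{lem:rho}(c), the edges between two
fibres form a matching.

Let $X_j$ and $Y_j$ be the sets of points and hyperplanes whose fibres have at
least $j$ vertices. The number of edges between $W_2$ and $W$ is at most the
sum over $j$ of the number of incidences between $X_j$ and $Y_j$. The incidence
graph has density less than $1/|F|$ and second singular value $|F|^{3/2}$. By
the expander mixing lemma and the Cauchy--Schwarz inequality,
\[
 \frac{d|W|}2\le\sum_j\Bigl(\frac{|X_j||Y_j|}{|F|}
 +|F|^{3/2}\sqrt{|X_j||Y_j|}\Bigr)
 \le\frac{n_k|W|}{|F|}+|F|^{3/2}\sqrt{n_k|W|}.
\]
The last term is at most $q^{5/3+O(\eps)}|W|\le d|W|/4$.
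\end{proof}

\subsection{Two automorphisms}\label{sec:automorphisms}

\begin{lemma}\label{lem:auto}
The field $F$ has internal automorphisms $\tau_2',\tau_3'$ with
$\tau_2'(\xi)=\tau_3'(\xi)^3$ for all $\xi\in F$, and
\[
 (d/4)^h\le|F|^{2h-1}\,|\Fix\tau_i'|\qquad(i=2,3).
\]
\end{lemma}

\begin{proof}
Every finite subset of $W_1\cup W_2$ lies in a forest containing $S$. These
subsets form a directed family, so one of the two ways of matching the classes
of $G$ with those of the model graph is available for all of them. We use only
realizations of that kind. Say $W_2$ is mapped to the quadric $Q$; otherwise
exchange the roles of $W_1$ and $W_2$ below. Let
\begin{align*}
 P_2&=\{(\chi_1(u)/\chi_4(u),\ \chi_2(u)/\chi_4(u)):u\in N(v_1)\cap W_2\},\\
 P_3&=\{(\chi_1(y)/\chi_4(y),\ \chi_3(y)/\chi_4(y)):y\in N(v_0)\cap W_1\}.
\end{align*}
Two neighbours of $v_1$, or of $v_0$, can be made siblings in a forest, so their
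$\chi$-values are not proportional. At most two points of a quadric share the
displayed coordinates. Hence $|P_i|\ge d/4$.

Fix $i$, let $M=\operatorname{diag}(\gamma_1',\gamma_i')$, and put
\[
 T_r=\{z\in F^2:M^jz\in P_i-P_i\text{ for }0\le j<r\}.
\]
For random shifts $b_j\in F^2$, the expected number of $z$ with
$M^jz+b_j\in P_i$ for all $j<r$ is $|F|^2(|P_i|/|F|^2)^r$. Differences of such
$z$ lie in $T_r$, so
\begin{equation}\label{eq:shifts}
 |T_r|\ge|F|^2\bigl(d/(4|F|^2)\bigr)^r.
\end{equation}
Take finitely many elements of $T_r$ and a realization containing the vertices
that witness them. By Lemma~\ref{lem:frame}, there are $\alpha,\beta\in K^*$
such that the additive map $\omega(z)=\tau_i(\alpha z_1)-\beta z_2$ takes the
relevant points of $P_i$ into one coset of $Z_i$. Also
$\omega(Mz)=\gamma_i\omega(z)$. By Lemma~\ref{lem:algebra}(b), $\omega$
vanishes on the chosen elements of $T_{h+1}$, and takes those of $T_h$ into a
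one-dimensional space over $\Fix\tau_i$.

In particular, the elements of $T_{h+1}$ have distinct first coordinates and
distinct second coordinates. Lemma~\ref{lem:order} gives $\delta(F)\le1$,
so~\eqref{eq:shifts} gives $\delta(T_{h+1})\ge2-(h+1)\eps=1-\eps$. Thus
$|T_{h+1}|^2>|F|$. By the pigeonhole principle, every $\xi\in F$ equals
$z_1/z_1'$ for some $z,z'\in T_{h+1}-T_{h+1}$ with $z'\ne0$. Choose these
internally, and set $\tau_i'(\xi)=z_2/z_2'$. Then $\tau_i'(\xi)=\tau_i(\xi)$ in
every realization containing the witnesses. Any finitely many such equations
hold in a common realization. Hence $\tau_i'$ is an automorphism and
$\tau_2'(\xi)=\tau_3'(\xi)^3$.

Finally, consider the elements of $T_h$ with a given first coordinate. The
ratio of any two nonzero differences of their second coordinates is fixed by
$\tau_i'$. Hence $|T_h|\le|F||\Fix\tau_i'|$, and the lemma follows
from~\eqref{eq:shifts}.
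\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Write $|F|=3^{m'}$, so that $m'\le m+j_k$ by Lemma~\ref{lem:order}. Let
$k'\le l'$ be the degrees over $\mathbb F_3$ of the two fixed fields in
Lemma~\ref{lem:auto}. These fields meet in $\mathbb F_3$, so $k'$ and $l'$ are
coprime and $k'l'$ divides $m'$. We have
\[
 (d/4)^h\le3^{(2h-1)m'+k'},\qquad d_k^h=3^{(2h-1)m+k},\qquad
 d=5\cdot3^{2h^2}d_k.
\]
Therefore
\begin{equation}\label{eq:final}
 (2h-1)(m'-m)+(k'-k)>2h^3.
\end{equation}
If $m'\le m+h^2$, then $k'\le\sqrt{m'}\le k+h$, and~\eqref{eq:final} fails. So
$m'>m+h^2$.

By~\eqref{eq:final}, $k'>k-2hj_k\ge k-\sqrt k/5$. Hence $k'l'>m'/2$, so
$k'l'=m'$, and it follows that $l'-k'<\sqrt k$. Moreover,
\[
 (k'+l')^2\ge4m'>4m+h^2=(2k+h)^2,
\]
so $k'+l'\ge2k+h+1$. Consequently
\[
 4m'=(k'+l')^2-(l'-k')^2>4m+3k.
\]
This contradicts $m'\le m+j_k$.
\end{proof}

\section{Further questions}\label{sec:further}

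Our graph $H$ is very large, and since $N$ is obtained by compactness, the
proof gives no bound on its size. It would be interesting to find a small
example. We also do not know whether $(\log n)^{1/4}$ can be replaced by
$\log n$ in Theorem~\ref{thm:main}, which would make the upper bound
in~\eqref{eq:trivial} sharp. This would follow from plateaus that extend from
$n$ to $n^{1+c}$. Finally, the bound $2^{O(\ex(n,H))}$ is shown to fail only
along a sparse sequence. It may still hold for infinitely many $n$ whenever $H$
contains a cycle. Ferber, McKinley and Samotij~\cite{fms} proved this when
$\ex(n,H)$ exceeds the probabilistic deletion bound by a power of $n$.

\section*{AI disclosure}

This paper was written by an AI system. Its proofs have not been refereed or
formally verified.

\end{document}
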